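# Viscosity-Independent Nonlinear Stability of Two-Dimensional Poiseuille Flow via a Scaling Vector Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 2D Navier–Stokes equations near the Poiseuille flow $(y^2,0)$ on $\mathbb T\times\mathbb R$ and prove that the transition threshold exponent is $0$ in a Gevrey class. Perturbations below a fixed size, independent of the viscosity $\nu$, undergo enhanced dissipation at the rate $\nu^{1/2}$, inviscid damping and vorticity depletion. The proof measures regularity with the scaling field $t\partial_t-\frac12y\partial_y$ centered at the critical point. An energy estimate built on a dilation multiplier controls high derivatives, and pointwise estimates recover the linear decay rates.

## 1. Introduction

Consider the Navier–Stokes equations on $\mathbb T\times\mathbb R$,
$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla P=\nu\Delta\mathbf u,\qquad\nabla\cdot\mathbf u=0 .$$
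The Poiseuille flow $(y^2,0)$, with pressure $2\nu x$, is a steady solution. Write $\mathbf u=(y^2,0)+u$, where $u=(\bar u,0)+(-\psi_y,\psi_x)$ and $\psi$ has zero mean in $x$. The vorticity $\omega=\Delta\psi-\bar u_y$ and the mean flow satisfy
$$\partial_t\omega+y^2\omega_x-2\psi_x+u\cdot\nabla\omega=\nu\Delta\omega,\qquad \partial_t\bar u-\nu\bar u_{yy}=\partial_y\overline{\psi_x\psi_y}. \tag{1.1}$$
The transition threshold problem [1] asks for the least $\gamma\ge0$ such that data of size $\ll\nu^\gamma$, in a given norm, keep the stabilizing behavior of the linearized flow.

For the Couette flow on $\mathbb T\times\mathbb R$:

- $\gamma\le1/3$ in Sobolev spaces [2, 3];
- $\gamma=0$ in Gevrey classes, by Bedrossian, Masmoudi and Vicol [4].

The second result builds on the nonlinear inviscid damping theorem of Bedrossian and Masmoudi [5], which was extended to monotone flows in [6, 7].

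For flows with a critical point, the known exponents are positive:

- for Poiseuille flow on $\mathbb T\times\mathbb R$, $3/4+$ [8], then $2/3$ [9, 10], and $5/8$ by Zhang [11];
- for Poiseuille flow in a channel with Navier slip, $5/8$ [12] and $1/3$ [13];
- for Kolmogorov flow on a non-square torus, $1/3$ [14].

The exponent $1/3$ relies on vorticity depletion. This effect was predicted in [15] and proved for the linearized equations in [16, 17, 18]. Nonlinear inviscid damping and depletion near non-monotone flows are listed as open in [19].

**Does a shear flow with a critical point have a basin of stability that does not shrink as $\nu\to0$?** We show that Poiseuille flow does.

**Notations.** We write $\bar f$ for the mean in $x$, $f_{\ne}=f-\bar f$, and $f_k$ for the Fourier modes in $x$. The norm $\|\cdot\|$ is that of $L^2$, and $\langle y\rangle=(1+y^2)^{1/2}$.

**Theorem 1.1.** *There are absolute constants $\sigma>1$ and $c>0$ with the following property. For all $R_*\ge1$ and $\kappa>0$ there are $c_*,C>0$, independent of $\nu\in(0,1]$, such that if $u_{\rm in}$ is divergence free and*
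$$\|\langle y\rangle^{j+1}\partial_x^i\partial_y^ju_{\rm in}\|\le\varepsilon_*R_*^{i+j}\big((i+j)!\big)^\sigma\quad(i,j\ge0),\qquad\varepsilon_*\le c_*, \tag{1.2}$$
*then for all $t\ge0$*
$$\begin{aligned}\|\omega_{\ne}(t)\|&\le C\varepsilon_*\min\{1,\langle t\rangle^{\kappa}\langle\nu t^3\rangle^{-6/5}\}\,e^{-c\nu^{1/2}t},\\ \|u_{\ne}(t)\|&\le C\varepsilon_*\langle t\rangle^{-1+\kappa}e^{-c\nu^{1/2}t}.\end{aligned} \tag{1.3}$$
*Moreover, there is a point $y_c=O(\varepsilon_*)$ such that, for $0\le t\le\nu^{-0.49}$,*
$$\begin{aligned}|u_{1,\ne}|&\le C\varepsilon_*\langle t\rangle^{-1+\kappa},\qquad |u_2|\le C\varepsilon_*\langle t\rangle^{-2+\kappa},\\ |\omega_{\ne}|&\le C\varepsilon_*\langle t\rangle^{\kappa}\big(|y-y_c|^2+\langle t\rangle^{-1}\big).\end{aligned} \tag{1.4}$$

**Remark 1.1.** Thus $\gamma=0$ in the class (1.2), as in [4]. This class contains all small compactly supported Gevrey-$\sigma$ fields, and no symmetry is assumed. The last bound in (1.4) is vorticity depletion.

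**Remark 1.2.** The constants do not depend on $\nu$. Letting $\nu\to0$ and using compactness, we obtain (1.4) for the Euler equations, for all $t\ge0$.

**Remark 1.3.** Our $\sigma$ is close to $1$, and we do not determine the optimal Gevrey index. The theorem says nothing about the rough data treated in [11].

## 2. Outline of the proof

### 2.1. Decomposition along a moving parabola

Given $\beta(t)$ and an increasing diffeomorphism $\Phi(t,\cdot)$, put $x=X+\int_0^t\beta$ and $y=\Phi(t,Y)$. The background shear is $V=\beta+Y^2$. Set
$$\rho=1/\Phi_Y,\quad\partial=\rho\partial_Y,\quad\Delta=\partial_X^2+\partial^2,\quad q=V_{yy}=2\rho(Y\rho)_Y,\quad\dot V=\beta'-2Y\rho\Phi_t,$$
$$U=y^2+\bar u-V,\qquad v=(U-\partial\psi,\psi_X),\qquad w=\Delta\psi-\partial U .$$
With $D=\partial_t+Y^2\partial_X$ and $\mathcal T=v_1\partial_X+(v_2-\Phi_t)\partial$, equations (1.1) become
$$Dw=q\psi_X+\nu\Delta w-\mathcal Tw+f_0,\qquad f_0=\partial(\dot V-\nu q), \tag{2.1}$$
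$$\partial_tU=\nu\partial^2U+\nu(q-2)+G-\dot V,\qquad G=\overline{\psi_Xw}-\Phi_t\bar w. \tag{2.2}$$
We split $U=U^e+U^\nu$, where $U^e=\bar u_{\rm in}+\int_0^t(G-\dot V)\,ds$ at fixed $Y$.

The background is updated at the times $T_j=\Theta^jt_0$. Let $\chi,\phi$ be Gevrey-$\sigma$ functions such that:

- $\chi$ is nondecreasing, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$;
- $\phi$ is supported in $[-1,1]$, has integral $1$, and has vanishing moments of orders $1,\dots,n_*$.

Define
$$\mathcal S_jh(Y)=\iint\phi(a)\phi(b)\,h\big(e^{aT_j^{-\theta}}Y+bT_j^{-1/2}\big)\,da\,db,\qquad g_j=\mathcal S_jU^e(T_j),$$
$$\beta=\sum_j\chi(t/T_j)g_j(0),\qquad\Phi=Y-\sum_j\chi(t/T_j)\frac{g_j(Y)-g_j(0)}{2Y}.$$
The definition is causal, $\Phi=Y$ for $t\le t_0$, and
$$\dot V=\sum_j\partial_t[\chi(t/T_j)]\,\big(g_j+(\rho-1)(g_j-g_j(0))\big). \tag{2.3}$$

### 2.2. Key ideas

We use the fields
$$S=t\partial_t-\tfrac12Y\partial_Y,\qquad\Gamma=\partial_Y+2tY\partial_X,\qquad\tfrac12Y\Gamma=tD-S .$$
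Both commute with $tD$, up to multiples of $D$ in no way affecting the estimates: precisely, $[\Gamma,D]=0$ and $DS=(S+1)D$. Unlike $\Gamma$, the field $S$ has a bounded commutator with $\Delta$, relative to $\Delta$. It therefore respects both the Biot–Savart law and the viscosity.

**The first idea is to let the high norm grow like $\exp(t^a)$ with $a$ small.** Then only derivatives of order at most $t^{Ca}$ matter, and a power gain in time pays for any fixed loss of derivatives. Echoes are controlled by one Fourier multiplier in the physical frequency. The linear commutators are absorbed by the dilation multiplier of [11].

**The second idea is to obtain depletion by duality.** Near $Y=0$ the linearized equation is a power-small perturbation of a model whose adjoint is the radial Schrödinger equation in $\mathbb R^5$.

These arguments reach the time $T_*=\nu^{-1/2.01}$. By then $\|\omega_{\ne}\|\lesssim\nu^{3/5}$, and a perturbative argument finishes the proof.

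Several tools come from earlier work:

- coordinates adapted to the mean flow, from [5, 11], here with a Nash–Moser type update;
- $\Gamma$, from [20], and scaling fields, from [21];
- generating series, from [22];
- positive commutators for shear flows, from [23, 11];
- Fourier splitting, from [24].

### 2.3. Parameters

We choose absolute constants $1\gg c_0\gg\tau_0\gg\ell\gg\delta\gg\sigma-1$, and then $\theta\ll\min(\delta,\kappa)$. Put $\sigma'=\sigma+\delta/(80\ell)$ and fix $n_*\ge5/\theta$. Next $\Theta,\mu_1,t_0,K$ are taken large, in this order. Finally $\varepsilon=K\varepsilon_*$ is small.

Constants in $\lesssim$ do not depend on $\nu,t,t_0,K$. The symbol $o(1)$ denotes a quantity that is small for large $t_0$ and small $\varepsilon$. In exponents, $c$ and $C$ are absolute, and $c\gg\tau_0$. We write $A\preceq B$ for $A\lesssim t^{C\theta}B$.

In Sections 3–6 we have $t_0\le t\le T\le T_*$, so that $\nu\le t^{-2.01}$. By cutting off the data and passing to the limit, we may assume that the solution is smooth and rapidly decreasing in $y$.

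## 3. Vector fields, multipliers and the bootstrap

### 3.1. Generating series

Put
$$r=(Y^2+1/t)^{1/2},\qquad\hat r=r/\langle Y\rangle,\qquad\lambda=t^{-1+c_0}\langle t^{2c_0}Y\rangle^{-2}.$$
For $\alpha\in\mathbb N^4$ and $n=|\alpha|$, let
$$Z^\alpha=\lambda^{\alpha_4}\partial_Y^{\alpha_4}(\Gamma/t)^{\alpha_3}S^{\alpha_2}\partial_X^{\alpha_1}.$$
We identify a function $h$ with the formal series $\sum_\alpha z^\alpha Z^\alpha h/\alpha!$. Products of functions become products of series. Derivatives in $t,X,Y$ and explicit weights act on each coefficient.

The variable $z_4$ is the formal shift $Y\mapsto Y+z_4\lambda$. Put $J=1+z_4\lambda_Y$. From
$$S\partial_Y=\partial_Y(S+\tfrac12),\qquad S\Gamma=\Gamma(S+\tfrac12),\qquad[\Gamma,\partial_Y]=-2t\partial_X$$
we get, on the series of any function,
$$\begin{gathered}\partial_X=\partial_{z_1},\qquad S=\partial_{z_2}-\tfrac12z_3\partial_{z_3}+(\tfrac12+S\lambda/\lambda)z_4\partial_{z_4},\\ \lambda\partial_Y=J\partial_{z_4},\qquad\Gamma=tJ\partial_{z_3}+a_2\partial_X,\end{gathered} \tag{3.1}$$
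where $a_2=2t[Y-J(Y+z_4\lambda)]=O(t^{c_0})$.

The operator $\partial$ becomes the derivation $\rho\partial_Y+\rho_1\partial_X$. Here $\rho$ now denotes $e^{z_2/2}J^{-1}$ times the series of $1/\Phi_Y$, and $\rho_1=-2z_3J\rho$. Equation (2.1) becomes
$$(D+t^{-1}\mathsf N+a_1\partial_X)w=e^{z_2}\big(q\psi_X+\nu\Delta w-\mathcal Tw+f_0\big), \tag{3.2}$$
where
$$\mathsf N=z_3\partial_{z_3}+\mathfrak d\,z_4\partial_{z_4}\ge0,\quad\mathfrak d=-t\lambda_t/\lambda=1+O(c_0),\quad a_1=2Yz_4\lambda+z_4^2\lambda^2=O(t^{-1-c_0}).$$
Equation (2.2) transforms in the same way. We also have the null form
$$\mathcal T=a\partial_X+b\Gamma,\qquad a=U-\rho\Gamma\psi+(2tY\rho-\rho_1)\Phi_t,\qquad b=\rho(\psi_X-\Phi_t). \tag{3.3}$$

We use two kinds of pointwise Hilbert norms:
$$|h|_\mu^2=\sum_\alpha\Big|\frac{\langle n\rangle^{2\mu}t^{-\theta n}}{(n!)^{\sigma'}}Z^\alpha h\Big|^2,\qquad|h|_H^2=\sum_\alpha\Big|\frac{t^{-2\delta n+\delta\alpha_3}}{(n!)^{\sigma}}Z^\alpha h\Big|^2 .$$
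Let $j$ be the order of one factor in Leibniz's formula. The weights turn the multinomial coefficient into at most $\binom nj^{1-\sigma}$. This has three consequences.

- Both norms are algebra norms, also with polynomial weights in $n$. Multiplication by $z_i$ has norm $o(1)$.
- If $g$ has no constant term, then $\binom nj^{1-\sigma}(n-j+1)^\sigma\le n$ for $j\ge1$ gives
$$|\langle g\,\partial_{z_i}h,h\rangle_H|\lesssim t^{2\delta}|\langle n\rangle^3g|_H\,|\langle n\rangle^{1/2}h|_H^2. \tag{3.4}$$
For $i=3$ the factor $t^{2\delta}$ improves to $t^\delta$.
- If $g$ and $h$ contain only terms of order greater than $N_1$, with $N_1$ large, then
$$|\langle n\rangle^{10}gh|_H\lesssim2^{-(\sigma-1)N_1/2}|\langle n\rangle^{-10}g|_H|\langle n\rangle^{-10}h|_H. \tag{3.5}$$

By (3.1), each of $\partial_X,S,\Gamma/t,\lambda\partial_Y,\mathsf N$ costs a factor $t^\theta$ and one unit of $\mu$ in $|\cdot|_\mu$.

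### 3.2. The dilation multiplier

Let $\mathcal U_s=e^{isA}$ be the unitary group of dilations of the variable $\eta$ dual to $Y$. We use the following result.

**Lemma 3.1** ([11, Lemmas 3.2, 3.3 and Proposition 3.1]). *The operator*
$$M=\arctan(A/4)=\int_0^\infty\frac{e^{-4s}}{2is}(\mathcal U_s-\mathcal U_{-s})\,ds$$
*is self-adjoint and bounded on $L^2$ and on $H^{\pm1}(\mathbb T\times\mathbb R)$. For $k\ne0$ and $H_k=Y^2+2(k^2-\partial_Y^2)^{-1}$,*
$$\langle i[H_k,M]f,f\rangle\gtrsim\|(k^2-\partial_Y^2)^{-1/2}f\|^2 .$$

The integral formula also shows that $M$ is bounded in the norm $\|\mathsf h\,\cdot\|$ whenever $|Y\mathsf h'|\le2\mathsf h$. Indeed, conjugation by $\mathsf h$ changes $\mathcal U_s$ by $O(|s|e^{2|s|})$.

### 3.3. The bootstrap

Let $\Delta_0=\partial_X^2+\partial_Y^2$, and define
$$L=t^{1/2+\ell},\quad\Xi=(L^2-\Delta_0)^{1/2},\quad m=\frac{t^3}{\Xi^2(t^{1-3\ell}+\Xi)},\quad m'=\frac{Lm}{\Xi}.$$
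Put $\mathsf g=\langle Y/t^3\rangle$ and $\vartheta=(1+n/t^4)^{-1}$. With a small absolute $\delta_0>0$, and $L^2$ norms built on $|\cdot|_H$, let
$$E=\|\mathsf gw\|^2+t^2\|U\|^2+\|\vartheta mw\|^2-\delta_0\langle\operatorname{sgn}(k)M\vartheta m'w,\vartheta m'w\rangle .$$

We say that $\mathbf P(\mu,\tau)$ holds if, with $B=\varepsilon t^\tau$,
$$|w_{\ne}|_\mu\lesssim B\hat r^2\langle Y\rangle^{-1},\qquad|\psi|_\mu\lesssim Bt^{-2},\qquad|U|_\mu\lesssim Bt^{-1.005},$$
$$|\partial_Y^4w|_\mu\lesssim Br^2(tr)^4\quad\text{for }|Y|\le1 .$$
The bootstrap hypotheses on $[t_0,T]$ are:

- **(B1)** the scalar bound $|U^e(T_j)|\le\varepsilon T_j^{-1.999}\langle Y\rangle^{-1}$ for $T_j<T$;
- **(B2)** $\mathbf P(\mu_1,\tau_0)$ with constant $1$;
- **(B3)** $E\le\varepsilon^2\exp(t^{20\ell})$.

On $[0,t_0]$ all the quantities involved are at most $\varepsilon t_0^{-100}$. This is Lemma 6.3, whose proof does not use the bootstrap.

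To have finite, continuous quantities, fix $N\gg T_*^{100}$. Truncate the first two terms of $E$ at $n\le N$, the last two at $n\le N-1$, and $|\cdot|_\mu$ at $n\le N/2+\mu$. All estimates below hold for these sums, uniformly in $N$.

**Lemma 3.2.** *Assume (B1). In either norm, with any polynomial weight in $n$, and for $i\le20$,*
$$|\partial_Y^i(\rho-e^{z_2/2})|\le o(1)\langle Y\rangle^{-2}\hat r^{-(i-1.9)_+},\qquad|\partial_Y^i(q-2)|\lesssim\varepsilon\langle Y\rangle^{-2}\hat r^{-(i-1.9)_+},$$
$$|\partial_Y^i\Phi_t|+\hat r^{-1}\langle Y\rangle^{-i}r^{i}\cdot r^{-i}\langle Y\rangle^{i}|\partial_Y^i\dot V|\lesssim\varepsilon t^{-2.998}r^{-1-i},\qquad|\partial_Y^if_0|\lesssim\varepsilon t^{-2.01}\hat r^{-i}\langle Y\rangle^{-2}.$$
*In particular $|\partial_Y^i\dot V|\lesssim\varepsilon t^{-2.998}r^{-i}\langle Y\rangle^{-1}$.*

*Proof.* Integration by parts in the two variables of $\mathcal S_j$ gives
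$$|\partial_Y^b(Y\partial_Y)^ng_j|\le\varepsilon C^{n+b+1}T_j^{-1.999+\theta n+b/2}((n+b)!)^\sigma\langle Y\rangle^{-1}. \tag{3.6}$$
For $|Y|\le T_j^{-1/2}$, write the quotient in $\Phi$ as $\frac12\int_0^1g_j'(sY)\,ds$. Elsewhere use $\partial_Y=Y^{-1}(Y\partial_Y)$. Then the $j$-th term of $\partial_Y^i\Phi$ has norm
$$\lesssim\varepsilon T_j^{-1.998}(Y^2+1/T_j)^{-(1+i)/2}.$$
Sum over $T_j\le t$, and use (2.3) and the algebra property. Only a term with $T_j\approx t$ contributes to $\Phi_t$ and $\dot V$. ∎

The next lemma replaces the maximum principle for series. Here $|\cdot|=|\cdot|_\mu$ and $p=\lceil1/\theta\rceil+2$.

**Lemma 3.3.**

*(i) Let $(D+t^{-1}\mathsf N-\nu e^{z_2}\Delta)f=g$, and let $\mathsf h(t,Y)>0$ satisfy $|\mathsf h_Y|\lesssim t^{1/2}\mathsf h$. Then*
$$\sup\mathsf h|f|(t)\preceq\sup\mathsf h|f|(t_0)+\int_{t_0}^t\sup\big(\mathsf h|g|+(\mathsf h_t)_+|f|\big)\,ds+\varepsilon t^{-10},$$
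*provided $\mathsf hf_X$ and $\mathsf h\Gamma f$ are $O(\varepsilon t^C)$ in uniformly local $L^p$.*

*(ii) Let $Y^2\Delta f-e^{z_2}qf=h_0+\partial_Y(Yh_1)$, and let $\mathsf h=(t^{1/2}\hat r)^a$, with $a>0$ below a small absolute constant. Then $\|\mathsf hf\|_{L^p}\lesssim\|\mathsf hh_0\|_{L^p}+\|\mathsf hh_1\|_{L^p}$.*

*Proof.* (i) Put $\tilde f=\mathsf h\langle Y-Y_0\rangle^{-1}f$ and test with $|\tilde f|^{p-2}\tilde f$. The term $Y^2\partial_X$ drops out. The operator $\mathsf N$ and the decrease of the weights of $|\cdot|_\mu$ have a good sign. The diffusion has coefficients $o(1)$-close to those of $\Delta_0$, so it contributes at most $C\nu t\|\tilde f\|_{L^p}^p$, and $\int\nu t\,dt\le1$. The Gagliardo–Nirenberg inequality in the commuting directions $\partial_X,\Gamma$ turns the $L^p$ bound into a supremum bound, at the cost $t^{C/p}$.

(ii) Put $\tilde f=\mathsf hf$ and test with $-|\tilde f|^{p-2}\tilde f$. The left side is at least
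$$\tfrac12\int Y^2|\tilde f|^{p-2}|\nabla\tilde f|^2+\big(2-Ca-C/p-o(1)\big)\int|\tilde f|^p .$$
Young's inequality concludes. ∎

The proviso in (i) will always follow from the hypotheses, or from the same $L^p$ estimate with $\mu+1$.

## 4. Inviscid damping and vorticity depletion

**Proposition 4.1.** *There are absolute constants $\mu_0,c_1,C_0$ such that (B1) and $\mathbf P(\mu+\mu_0,\tau)$, with $C_0\theta\le\tau\le2\tau_0$, imply $\mathbf P(\mu,(1-c_1)\tau)$.*

We keep these hypotheses in Sections 4 and 5. We write $|\cdot|$ for $|\cdot|_{\mu'}$, where each step may lower $\mu'$ by an absolute amount. The total loss defines $\mu_0$. Any gain $t^{-c}$ absorbs the factors $t^{C\tau}$.

### 4.1. Derivative bounds and the null structure

**Lemma 4.1.** *We have*
$$\begin{aligned}|\partial_Y^jw_{\ne}|&\preceq B\hat r^2(tr)^j\langle Y\rangle^{-1}&&(j\le4),\\ |\partial_Y^j\psi|&\preceq Bt^{-2}(tr)^j\langle Y\rangle^{-2}&&(j\le6),\end{aligned} \tag{4.1}$$
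$$|\partial_Y^jU|\lesssim\varepsilon t^{-1-c}(t\hat r)^j\quad(j\le5),\qquad|\bar w|\preceq Bt^{-0.0025}\hat r, \tag{4.2}$$
$$|\Gamma w|\lesssim\varepsilon t^{1-c}\hat r^2,\qquad|\partial_Y\Gamma\psi|+|\Gamma v_1|\lesssim\varepsilon t^{-c}. \tag{4.3}$$

*Proof.* For $|Y|\ge\frac12$, the derivative $\partial_Y=\Gamma-2tY\partial_X$ costs $tr$. For $|Y|\le1$, we interpolate on intervals of length $1/(tr)\le r$. This proves the bounds on $w_{\ne}$.

The relation $\Delta\psi=w_{\ne}$ gives $|\psi_{YY}|\preceq|w_{\ne}|+t\langle Y\rangle|\psi|$. Squaring $2tY\partial_X=\Gamma-\partial_Y$ then gives
$$|\psi|\preceq|Y|^{-1}|\psi|+(tY)^{-2}|w_{\ne}|\qquad(|Y|\ge1),$$
with suprema in $X$ and a higher index on the right. Two applications yield the factor $\langle Y\rangle^{-2}$. The other bounds on $\psi$ follow by interpolation and by differentiating $\Delta\psi=w_{\ne}$.

For $U$ we have $|\partial_Y^jU|\preceq Bt^{j-1.005}$ everywhere. On $|Y|\le1$, interpolation gives $|\partial_Y^jU|\preceq Bt^{-1}(tr)^j(t^{-0.005}+r)$. Together these prove (4.2).

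The identity $\frac12Y\Gamma=tD-S$ and (3.2) now give
$$|Y\Gamma w_{\ne}|\preceq Bt^\tau\hat r^2\langle Y\rangle^{-1}(1+t^{0.99}r^2).$$
Use this for $|Y|\ge t^{-1/2}$, use (4.1) otherwise, and use (4.2) for $\bar w$. This bounds $\Gamma w$.

Commuting $\Gamma$ with $\Delta$ gives $|\partial_Y^2\Gamma\psi|\lesssim\varepsilon t^{1-c}$. Interpolate with $|\Gamma\psi|\preceq Bt^{-1}$ to complete (4.3). ∎

For $R\ge t^{1/2}$, define the local average
$$[h]_R(Y)=\sup_{X,\varphi}\Big|\int h(X,Y+s/R)\varphi(s)\,ds\Big| .$$
Here $\varphi$ is series-valued, supported in $[-1,1]$, and bounded by $1$ in $C^{j}$ for a fixed $j\le15$ that may rise at each step. Let $F=-(\mathcal Tw)_{\ne}$. Let $W$ be any number such that $|w_{\ne}|\preceq W\hat r^2\langle Y\rangle^{-1}$ at the time considered.

**Lemma 4.2.** *We can write $F=\partial_YF_1+F_0$ with*
$$[F_1]_R+\hat r[F_0]_R\lesssim\varepsilon t^{-5/2-c}R\,\hat r\langle Y\rangle^{-1}. \tag{4.4}$$
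*For $1\le\Lambda\le t^\tau$,*
$$\langle Y\rangle[w_{\ne}]_R\preceq W\hat r^2\min\Big\{1,\frac{\Lambda R}{tr}\Big\}^4+\mathbf 1_{|Y|\ge4\Lambda R/t}\,\frac{Bt^{-2}+\varepsilon t^{-5/2-c}R^2\hat r}{r^2}. \tag{4.5}$$

*Proof.* We have
$$\mathcal Tw=\partial\partial_X(v_2^2-v_1^2)+(\partial_X^2-\partial^2)(v_1v_2)-\Phi_t\partial w .$$
Write each outer $\partial$ as $\partial_Y\rho-\rho_Y+\rho_1\partial_X$. Use
$$|v_1|\preceq Bt^{-1}(\hat r+t^{-c}),\qquad|v_2|\preceq Bt^{-2}\langle Y\rangle^{-2}.$$
All terms then obey (4.4) directly, except $\partial_X(v_1^2)$. This term is $\preceq B^2t^{-2}\hat r(\hat r+t^{-c})\langle Y\rangle^{-1}$, which suffices for $r\le t^{-c'}$. For larger $r$, use
$$2tY\partial_X(v_1^2)=2v_1\Gamma v_1-\partial_Y(v_1^2)$$
and (4.3). They give $[\partial_X(v_1^2)]_R\preceq B^2t^{-2}r^{-1}(t^{-c}+R/t)$. A small $c'$ proves (4.4).

Since $\partial_t=t^{-1}(S+\frac12Y\partial_Y)$, the nonzero modes satisfy
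$$Y^2w_X-e^{z_2}q\psi_X=-t^{-1}\big(S+\mathsf N+\tfrac12Y\partial_Y\big)w-a_1w_X+e^{z_2}(\nu\Delta w+F). \tag{4.6}$$
For $|Y|\ge4\Lambda R/t$, divide by $Y^2$, move all $Y$-derivatives to the test function, and invert $\partial_X$. Both $1/(tr^2)$ and $\nu R^2/r^2$ are $\lesssim R/(tr)$. Therefore
$$[w_{\ne}]_R\preceq\frac R{tr}[w_{\ne}]_R+r^{-2}\big([\psi]_R+[F]_R\big),$$
with a higher index on the right. Four iterations give (4.5) in this region. Elsewhere (4.5) is the definition of $W$. ∎

Let $P_R$ be convolution in $Y$ with $R\phi_0(RY)$, where $\phi_0$ is an even bump function on $[-1,1]$ of integral $1$.

**Lemma 4.3.** *For $1\le\Lambda\le t^\tau$,*
$$|\psi|\preceq(\Lambda^8W+\Lambda^{-1/2}B)t^{-2},\qquad|\Gamma\psi|\lesssim\varepsilon t^{-1-c}. \tag{4.7}$$

*Proof.* Put $\tilde\psi=\rho^2\psi$, $R_0=\Lambda t^{1/2}$ and $f=\rho^{-2}P_{R_0}\tilde\psi$. In divergence form,
$$w_{\ne}=\tilde\psi_{YY}+\partial_Y(\mathcal L_1\tilde\psi)+\mathcal L_0\tilde\psi .$$
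Here $\mathcal L_0,\mathcal L_1$ contain only $X$-derivatives. Their coefficients involve at most two derivatives of $\rho$, and at most one for $\mathcal L_1$.

Apply $\partial_X^{-1}P_{R_0}$ to (4.6). The commutators of $P_{R_0}$ with $q,\mathcal L_0,\mathcal L_1$ gain $R_0^{-1}$. Its commutator with $Y^2$, and the linear terms on the right of (4.6), are $\preceq(rR_0/t)[w_{\ne}]_{R_0}$. For $P_{R_0}\partial_YF_1$, cut off at $|Y|\approx t^{-1/2}$ and keep the outer part in divergence form. We obtain the equation of Lemma 3.3(ii), with
$$|h_0|+|h_1|\preceq\frac{rR_0}t[w_{\ne}]_{R_0}+\varepsilon t^{-2-c}\langle Y\rangle^{-1}.$$
By (4.5), with $r_1=\Lambda^2t^{-1/2}$, the right side is
$$\preceq t^{-2}\langle Y\rangle^{-1}\big[(\Lambda^7W+\Lambda^{-1}B)\min\{1,r_1/r\}+\varepsilon t^{-c}\big].$$
Take $a$ smaller than this $c$. Lemma 3.3(ii) and the Gagliardo–Nirenberg inequality give
$$|f|\preceq(\Lambda^8W+\Lambda^{-1/2}B)\,t^{-2}(t^{1/2}\hat r)^{-a}.$$
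Since $\phi_0$ is even,
$$|(P_{2R}-P_R)\tilde\psi|\preceq R^{-2}[w_{\ne}]_R+R^{-1}Bt^{-2}.$$
Insert (4.5) and sum over dyadic $R\ge R_0$. This proves the first bound.

Now take $\Lambda=1$, $W=B$, and stop the sum at $R_1=t^{1-c'}$. Then
$$|P_{R_1}\tilde\psi|\preceq Bt^{-2}\big[(t^{1/2}\hat r)^{-a}+\min\{1,R_1/(tr)\}^2+t^{-c}\big].$$
Hence $|\Gamma P_{R_1}\tilde\psi|\lesssim\varepsilon t^{-1-c''}$ for $|Y|\le t^{c''}$, with a small $c''$. If $c'$ is small, (4.3) gives
$$|\Gamma(1-P_{R_1})\tilde\psi|\lesssim R_1^{-1}\sup\big(|\partial_Y\Gamma\tilde\psi|+t|\psi_X|\big)\lesssim\varepsilon t^{-1-c''}.$$
For $|Y|\ge t^{c''}$, use $|\Gamma\psi|\preceq Bt^{-1}\langle Y\rangle^{-2}$. ∎

By (3.3), (4.3) and (4.7),
$$|a|+|\Gamma b|\lesssim\varepsilon t^{-1-c},\qquad|b|\preceq Bt^{-2}\langle Y\rangle^{-1},\qquad|\mathcal Tw|\lesssim\varepsilon t^{-1-c}\hat r^2\langle Y\rangle^{-1}. \tag{4.8}$$
So far $c$ has not depended on $c_0$. We now require $c_0\le c/20$, and claim that
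$$|\partial_Y^j\mathcal Tw|\lesssim\varepsilon t^{-1-c_0/2}r^2(tr)^j\qquad(j\le4). \tag{4.9}$$
For $r\ge t^{-2c_0}$ this follows from (4.8), since $\partial_Y$ costs $t\langle Y\rangle\lesssim t^{2c_0}tr$.

For $r\le t^{-2c_0}$, expand $\mathcal Tw$. By (4.1) and (4.2), each term gains $r+t^{-c}$, except $b\,\partial_Y^5w$. In that term the fifth derivative is $\lambda^{-1}J\partial_{z_4}$, which costs only $t^{1-c_0}$ in this region. This proves (4.9). From now on $c\le c_0/2$.

### 4.2. Depletion at the critical point

**Lemma 4.4.** *For $1\le\Lambda\le t^\tau$ and $|Y|\le\Lambda t^{-1/2}$, we have $|w_{\ne}|\preceq(\Lambda^C\varepsilon+\Lambda^{-1}B)r^2$.*

*Proof.* In this region $\Gamma/t$ and $\lambda\partial_Y$ gain $t^{-1/3}$, by (4.1). So the coefficients with $\alpha_3+\alpha_4\ge1$ obey the bound, and we may set $z_3=z_4=0$. Then $\mathsf N=a_1=\rho_1=0$, and $\tilde q:=e^{z_2}q=2\rho^2+2Y\rho\rho_Y$.

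Let $\Pi_R$ be a smooth Fourier cutoff to $|\eta|\lesssim R$. Take $R=\Lambda^2t^{1/2}$ and $R'=t^{1/2}/\Lambda$. By (4.1), and by writing $w_{\ne}=\Delta\psi$ in divergence form,
$$|(1-\Pi_R)w_{\ne}|\preceq Br^2/\Lambda,\qquad|\Pi_{R'}w_{\ne}|\preceq B/(t\Lambda^2).$$
It remains to bound $(\Pi_R-\Pi_{R'})w_k(t,Y_0)$ for $|Y_0|\le\Lambda t^{-1/2}$. Polynomial losses in $k$ are absorbed by $X$-derivatives. We treat the frequencies of one sign, the other being symmetric.

*The test function.* Let $\mathfrak g(s,\eta)$, for $s\le t$, be a radial solution of
$$\mathfrak g_s=-ik\big(\mathfrak g_{\eta\eta}+4\eta^{-1}\mathfrak g_\eta\big),$$
which is the Schrödinger equation in $\mathbb R^5$. Put
$$\xi=\int_0^\infty\mathfrak g\,e^{iY\eta}\,d\eta,\qquad\zeta=\xi_{YY}.$$
Two integrations by parts give $\zeta_s=ik(Y^2\zeta-2\xi)$.

Choose $\mathfrak g(t)$ so that $\int w_k(t)\zeta(t)\,dY$ is the quantity to be bounded. Then $\mathfrak g(t)$ is smooth and supported in $R'\lesssim\eta\lesssim R$. After rescaling $\eta$ by $t^{1/2}$, the evolution lasts a time at most $|k|$. Thus all Schwartz seminorms of $t\mathfrak g$ are at most $(|k|\Lambda)^C$. Since $\mathfrak g$ is smooth up to $\eta=0$,
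$$|\partial_Y^j\xi(s,Y)|\lesssim(|k|\Lambda)^Ct^{-1}(|Y|+t^{-1/2})^{-1-j}\qquad(j\le4).$$
Let $r=r(s,Y)$. Suppose that $|h|\le Ar^j\langle Y\rangle^{-1}$ everywhere, and $|\partial_Y^ih|\le As^{(i-j)/2}$ for $i\le j$ and $|Y|\le2s^{-1/2}$. Then
$$\Big|\int\partial_Y^jh\;\xi\,dY\Big|\lesssim A(|k|\Lambda)^Ct^{-1}\log t. \tag{4.10}$$
To see this, cut $h$ off at $|Y|\approx s^{-1/2}$. Bound the inner part directly, and integrate the outer part by parts $j$ times.

*The almost conserved pairing.* Equation (3.2) gives
$$\frac d{ds}\int w_k\zeta=\int\Big[ik\big((\tilde q\psi_k)_{YY}-2w_k\big)+e^{z_2}\partial_Y^2(\nu\Delta w+F)_k\Big]\xi .$$
The leading terms cancel:
$$(\tilde q\psi_k)_{YY}-2w_k=(2Y\rho\rho_Y\psi_k)_{YY}+6(\rho\rho_Y\psi_k)_Y+2\big(k^2-(\rho\rho_Y)_Y\big)\psi_k .$$
Apply (4.10) as follows:

- to these three terms, with $A\preceq Bs^{-3/2}$;
- to $F$, with $j=2$ and $A\lesssim\varepsilon s^{-1-c}$, by (4.8) and (4.9);
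- to the viscous term in divergence form, with $j\le4$ and $A\preceq B\nu s$.

All three are integrable in $s$, with integral $\lesssim\varepsilon$. The weights of $|\cdot|_\mu$ decrease in time, so we may use those of time $t$ throughout. The value at $s=t_0$ is also bounded by (4.10). The pairing at time $t$ is therefore $\preceq\varepsilon(|k|\Lambda)^C/t$. ∎

### 4.3. Proof of Proposition 4.1

Take $\Lambda=t^{\tau/(C+1)}$ in Lemma 4.4, so that $|w_{\ne}|\preceq Br^2/\Lambda$ for $|Y|\le\Lambda t^{-1/2}$. Apply Lemma 3.3(i) to $w_{\ne}$ with
$$\mathsf h=\langle Y\rangle^3/(Y^2+\Lambda/t).$$
By (4.1), $\mathsf h|\psi_X|\preceq B/(t\Lambda)$. Moreover,
$$(\mathsf h_t)_+|w_{\ne}|\le\frac1t\cdot\frac{\Lambda/t}{Y^2+\Lambda/t}\,\mathsf h|w_{\ne}|\preceq\frac B{t\Lambda}.$$
Here we used Lemma 4.4 for $|Y|\le\Lambda t^{-1/2}$, and the middle factor elsewhere. The terms $F$ and $a_1w_X$ are integrable in time by (4.8). Hence $\mathsf h|w_{\ne}|\preceq B/\Lambda$.

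Together with Lemma 4.4, this shows that we may take $W=B/\Lambda$. Lemma 4.3, with $\Lambda^{1/9}$ in place of $\Lambda$, gives $|\psi|\preceq Bt^{-2}\Lambda^{-1/18}$. By interpolation, (4.1) improves by a factor $t^{-c\tau}$ for $\partial_Y^jw_{\ne}$ with $j\le3$, and for $\partial_Y^j\psi$ with $j\le4$.

Next apply Lemma 3.3(i) to $\partial_Y^4w$ with the decreasing weight $\mathsf h=t^{-4}r^{-6}$. The sources
$$8Y\partial_Y^3w_X,\qquad12\partial_Y^2w_X,\qquad\partial_Y^4(q\psi_X)$$
contribute $\preceq Bt^{-1-c\tau}$, by the improvement just obtained.

The remaining sources contribute $\lesssim\varepsilon t^{-1-c}$. For $\mathcal Tw$ this is (4.9). For $f_0$, $a_1w_X$ and the commutators with $\mathsf N$ and $\nu\Delta$, it follows from Lemmas 3.2 and 4.1. The highest such term is $\nu\rho_Y\partial_Y^5w$, in which the fifth derivative costs $t\langle Y\rangle$, and $\nu t\le t^{-1.01}$.

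The bound on $U$ is Proposition 5.1 below. Since $\tau\ge C_0\theta$, a large $C_0$ absorbs the factors $t^{C\theta}$. ∎

## 5. Estimates for the time-dependent shear flow

**Proposition 5.1.** *Under the hypotheses of Proposition 4.1,*
$$|U^e(T_j)|\le\tfrac12\varepsilon T_j^{-1.999}\langle Y\rangle^{-1}\quad(T_j\le T),\qquad|U|_\mu\lesssim\varepsilon t^{-1.007}\langle Y\rangle^{-1}.$$

*Proof. Step 1: the Reynolds stress.* Write $G=\partial_YQ+Q'$ with $Q=\rho^2\overline{\psi_X\psi_Y}$. Lemmas 3.2 and 4.1 give
$$|\partial_Y^jQ|\preceq B^2t^{-3}r(tr)^j\langle Y\rangle^{-2}\ \ (j\le5),\qquad|\partial_Y^jQ'|\preceq B^2t^{-3}(tr)^j\langle Y\rangle^{-1}\ \ (j\le4).$$
On a time interval $I\subset[s,2s]$, use these bounds directly for $|Y|\le s^{-1/2}$. Elsewhere substitute $Y\partial_Y=2t\partial_t-2S$ and integrate by parts in time. This gives
$$\Big|\int_IG\,dt\Big|\lesssim\varepsilon s^{-2+3\tau}\langle Y\rangle^{-1}. \tag{5.1}$$
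For a smooth cutoff $\varphi$ supported near $1$, the substitution can be repeated. Thus $G_s=\int\varphi(t/s)G\,dt$ satisfies the scalar bounds
$$s^{-\theta n_*}|(Y\partial_Y)^{n_*}G_s|+s^{-2}|\partial_Y^4G_s|\lesssim\varepsilon s^{-2+3\tau}\langle Y\rangle^{-1}. \tag{5.2}$$

*Step 2: the update.* In this step all functions are scalar, and the norm is $\sup\langle Y\rangle|\cdot|$. Let $V_i=\int_{T_i}^{2T_i}\dot V\,dt$. By (2.3), $V_i-g_i=O(\varepsilon^2T_i^{-1.999})$. Also, $V_i$ obeys (3.6) for orders up to $n_*$.

The vanishing moments of $\phi$ give, for $i\le n_*$,
$$|(1-\mathcal S_j)h|\lesssim T_j^{-\theta n_*}|(Y\partial_Y)^{n_*}h|+T_j^{-i/2}|\partial_Y^ih| .$$
Decompose $U^e(T_j)$ into four parts:

- the data together with the integral over an initial time interval;
- smooth dyadic pieces $G_s$;
- a last piece with $s\approx T_j$, which is bounded by (5.1);
- the sum $-\sum_{i<j}V_i$.

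By (5.2) and $\theta n_*\ge5$,
$$|(1-\mathcal S_j)U^e(T_j)|\lesssim\varepsilon T_j^{-2+3\tau}+\varepsilon\sum_{i<j}(T_i/T_j)^5T_i^{-1.999}\lesssim\varepsilon\big(T_j^{-2+3\tau}+\Theta^{-3}T_j^{-1.999}\big).$$
The constants here do not depend on $\Theta$, once $t_0$ is large. Since
$$U^e(T_{j+1})=(1-\mathcal S_j)U^e(T_j)+(g_j-V_j)+\int_{T_j}^{T_{j+1}}G\,dt,$$
the first claim follows from the choice of $\Theta,t_0,\varepsilon$. By (5.1) we also get the scalar bound $|U^e(t)|\lesssim\varepsilon t^{-1.999}\langle Y\rangle^{-1}$ for all $t\le T$.

*Step 3: derivatives.* We have
$$\partial_t\,\partial_Y^bS^iU^e=\partial_Y^b(S+1)^i(G-\dot V).$$
Integrate this on dyadic intervals, using (5.1) and Lemma 3.2. For $n\ge n_*$, the weight of $Z^\alpha$ decreases between times $s$ and $t$ by at least the factor $(s/t)^5$. So these coefficients are $\preceq\varepsilon t^{-1.998}\langle Y\rangle^{-1}$ in $\ell^2$.

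The finitely many coefficients with $n<n_*$ follow by interpolation with $n=0$. This is done in the coordinates $(\log t,\,t^{1/2}Y)$, where $S=\partial_{\log t}$, on boxes that extend backward in time. Hence
$$|U^e|\preceq\varepsilon t^{-1.998}\langle Y\rangle^{-1},\qquad|\partial^2U^e|\preceq\varepsilon t^{0.002}\langle Y\rangle^{-1}.$$
Finally, $(\partial_t-\nu\partial^2)U^\nu=\nu(q-2+\partial^2U^e)$. Lemma 3.3(i) with $\mathsf h=\langle Y\rangle$ gives
$$\langle Y\rangle|U^\nu|\preceq\varepsilon\nu t^{1.002}+\varepsilon t^{-10}\lesssim\varepsilon t^{-1.008}. \qquad∎$$

## 6. The Gevrey energy estimate

**Proposition 6.1.** *Assume (B1), (B3) and $\mathbf P(\mu_0+10,C_0\theta)$. Then $E\le\frac12\varepsilon^2\exp(t^{20\ell})$ on $[t_0,T]$.*

All norms in this section are built on $|\cdot|_H$.

### 6.1. Linearization around the low derivatives

Let $\psi^\circ,U^\circ$ be the truncations of the series to $n\le N_1=t^{40\ell}$. Let $v^\circ,w^\circ$ be the corresponding velocity and vorticity, and put $v^\bullet=v-v^\circ$, $w^\bullet=w-w^\circ$.

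For $n\le N_1$, the weight of $|\cdot|_H$ is at most $t^{-\delta n/3}$ times that of $|\cdot|_0$. So the estimates of Sections 4 and 5 hold for the truncations in $|\cdot|_H$, with polynomial weights in $n$. In particular,
$$\begin{gathered}|\psi^\circ|\preceq t^{-2},\quad|U^\circ|\lesssim t^{-1-c},\quad|v_1^\circ|\preceq t^{-1}(\hat r+t^{-c}),\quad|\partial v_1^\circ|\preceq\hat r(\hat r+t^{-c}),\\ |\partial w^\circ|\preceq t(\hat r+t^{-c}),\quad|w_X^\circ|\preceq\langle Y\rangle^{-1},\end{gathered} \tag{6.1}$$
and the same holds for their $X$-derivatives.

With $\nabla=(\partial_X,\partial)$ in the nonlinear terms, write
$$-v\cdot\nabla w+f_0=-\mathcal N+\mathcal R,$$
$$\mathcal N=v^\circ\cdot\nabla w+v\cdot\nabla w^\circ,\qquad\mathcal R=v^\circ\cdot\nabla w^\circ-v^\bullet\cdot\nabla w^\bullet+f_0 .$$
We have $\|\langle n\rangle\mathsf g\mathcal R\|\lesssim\varepsilon t^C$. For the first term this follows from (4.1) and Proposition 5.1. For the second, use the null form, Sobolev embedding in $\partial_X,\Gamma$, (3.5) and (B3).

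Until Section 6.3, all norms carry a common weight $\varpi(n)$ with $\varpi(n)/\varpi(n')\lesssim\langle n-n'\rangle^2$. Define
$$\mathcal A=\|\mathsf gw\|+t\|U\|+\|mw\|,\qquad\mathcal V=\nu^{1/2}\|\Xi(1+m)w\| .$$
Let $\mathcal B$ be $t^{2\delta}\mathcal A$, computed with the extra weight $\langle n\rangle^\sigma$. It controls one application of $\partial_X,S,\mathsf N$ or $\Gamma/t$. We will use
$$m\le t^{1+\ell},\quad\Xi^2m\le t^{2+3\ell},\quad\Xi^3m\le t^3,\quad\Xi^j(1+m)\gtrsim t^j\ \ (j=1,2), \tag{6.2}$$
and $m\approx m'\approx t^{1+\ell}$ at frequencies $\lesssim L$.

**Lemma 6.1.** *Let $\mathfrak m\in\{1,m,m',m/\Xi,\Xi^{-2}\}$. Then $\|\mathfrak m\psi\|_{H^2}\lesssim\|\mathfrak mw_{\ne}\|$. For $s=0,1$,*
$$\|\mathfrak m(e^{z_2}q\psi-2\Delta_0^{-1}w_{\ne})\|_{H^s}\le o(1)\|\mathfrak mw_{\ne}\|_{H^{s-2}},$$
$$\|\mathfrak m(e^{z_2}\Delta-\Delta_0)w\|_{H^{-1}}\le o(1)\|\mathfrak mw\|_{H^1}.$$

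*Proof.* Conjugating a multiplication operator $g(Y)$ by $\mathfrak m$ at most replaces $\hat g$ by $\langle\eta/L\rangle^4|\hat g|$. For $g=\rho-e^{z_2/2}$ or $g=q-2$, the resulting function has $H^2$ norm $o(1)$, by Lemma 3.2. The space $H^2(\mathbb R)$ multiplies $H^s$ for $|s|\le2$. A Neumann series for $\Delta^{-1}$ concludes. ∎

In the same way, $\Phi_t$, $a_1$ and $\mathfrak d-1$ keep their sizes under conjugation. We also use two standard facts about these symbols. A commutator with $Y$ gains $\Xi^{-1}$. Symbols of order zero are bounded on weighted $L^2$ spaces, for weights that vary on scales at least $t^{-1/2}\gg L^{-1}$.

Let $\Pi$ be a smooth cutoff to frequencies $\lesssim L$. Put
$$\psi^\flat=\Pi\psi,\qquad\psi^\sharp=\psi-\psi^\flat,\qquad\Psi=\psi^\sharp-\partial_Y^{-1}(1-\Pi)(U/\rho),$$
and $v^\sharp=\nabla^\perp\Psi$, $v^\flat=v-v^\sharp$. By (6.2),
$$\|v\|+\|\nabla\Psi\|\lesssim t^{-1}\mathcal A,\qquad\|\Psi\|\lesssim t^{-2}\mathcal A,\qquad\|\psi_X^\sharp\|\lesssim t^{-2}\mathcal B .$$
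With $\mathsf h=r(1+t^{6\ell}\hat r)$, the quantities to be estimated are
$$\mathcal Q_0=\mathcal A+t^2\|(\hat r+t^{-c})\psi_X^\sharp\|,\qquad\mathcal Q_1=\|\mathsf h\,\Xi^{-1}mw_X\|,\qquad\mathcal Q_2=t^{-\ell}\|m\psi_X\| .$$
Note that $\|\psi_X^\flat\|\lesssim\mathcal Q_2/t$.

Split $\mathcal N=\mathcal N^\sharp+\mathcal N^\flat$ according to $v=v^\sharp+v^\flat$. Since $v^\circ$ is divergence free,
$$\mathcal N^\sharp=\Delta(v^\circ\cdot\nabla\Psi)-2\sum_{i,j}\nabla_i\nabla_j(\nabla_iv_j^\circ\,\Psi).$$
Every entry of $\nabla v^\circ$ is $\preceq t^{-1}$, except $\partial v_1^\circ$. Put $g=-2\partial v_1^\circ$. Then (6.1) gives
$$\mathcal N^\sharp=\nabla^2F_2+\partial\partial_X(g\Psi),\qquad\|F_2\|\preceq t^{-3}\mathcal Q_0,\qquad\|\hat r^{-1}\partial_X(g\Psi)\|\preceq t^{-2}\mathcal Q_0, \tag{6.3}$$
where $\nabla^2F_2$ stands for a sum of second derivatives.

For $\mathcal N^\flat$ we exchange the roles of the two factors. With $(v_2^\circ,-v_1^\circ)$ playing the role of $\nabla\Psi$,
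$$\mathcal N^\flat=\Delta\mathcal K(v^\flat)-2\sum_i\nabla_i\mathcal K(\nabla_iv^\flat),\qquad\mathcal K(h)=h_1v_2^\circ-h_2U^\circ+\partial(h_2\psi^\circ)-\psi^\circ\partial h_2 .$$
Derivatives of $v^\flat$ cost $L$. So (6.1) and (6.2) give
$$\|m\mathcal N^\flat\|\preceq\mathcal Q_2+t^{-1+3\ell}\mathcal A,\qquad\|\Xi^{-2}\mathcal N^\flat\|\preceq t^{-2}\mathcal Q_2+t^{-3}\mathcal A. \tag{6.4}$$

### 6.2. The resonance estimate

**Lemma 6.2.** *We have*
$$t^{-1+9\ell}\mathcal Q_0+\mathcal Q_1+\mathcal Q_2\preceq\mathcal Z:=t^{-1+9\ell}\mathcal A+t^{-1-\ell}\mathcal B+t^{-1/2-c}\mathcal V+t^3\|\mathcal R\| .$$

*Proof.* On nonzero modes, (4.6) reads
$$Y^2w_X-e^{z_2}q\psi_X=-\tfrac1{2t}Y\partial_Yw+h+e^{z_2}(\nu\Delta w-\mathcal N+\mathcal R). \tag{6.5}$$
Here $h$ collects $t^{-1}(S+\mathsf N)w$, $a_1w_X$ and $\Phi_t\partial w$. It satisfies $\|(1+m)h\|\lesssim t^{-1}\mathcal B$, apart from the last term, which is $O(t^{-2})\partial w$.

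In Steps 1 and 2 we replace $Y^2$ by $r^2$, and put $t^{-1}w_X$ into $h$. The commutator of a multiplier with $Y^2$ is then smaller than the left side by the factor $(rL)^{-1}\le t^{-\ell}$, and is absorbed. We omit $\mathcal R$, whose contribution is covered by $t^3\|\mathcal R\|$.

*Step 1.* Apply $r^{-1}\Xi^{-2}$ to (6.5). Using $r^{-1}\le t^{1/2}$ and (6.2)–(6.4),
$$t^2\|r\Xi^{-2}w_X\|\preceq\mathcal A+t^{-1/2}\mathcal B+t^{1/2}\mathcal Q_2+t^{0.495}\mathcal V+t^{-1/2}\mathcal Q_0 .$$
Since $\Delta(Y\psi_X)=Yw_X+O(|\psi_X|+|\nabla\psi_X|)$, Lemma 6.1 with $\mathfrak m=\Xi^{-2}$ gives
$$\|r\psi_X^\sharp\|\lesssim\|r\Xi^{-2}w_X\|+t^{-1/2}\|\psi_X\| .$$
Therefore
$$t^{-1+9\ell}\mathcal Q_0\preceq\mathcal Z+t^{-1/4}\mathcal Q_2. \tag{6.6}$$

*Step 2.* Apply $\mathsf hr^{-2}\Xi^{-1}m$, and use $\mathsf hr^{-2}\lesssim\min\{t^{1/2},t^{6\ell}/r\}$. The terms of (6.5) contribute as follows.

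| Term | Bound |
|---|---|
| $h$ | $t^{-1-\ell}\mathcal B$ |
| $t^{-1}Y\partial_Yw$ | $t^{-1+6\ell}\mathcal A$ |
| $q\psi_X$ | $\mathcal Q_2$ |
| $\nu\Delta w$ | $t^{-0.505}\mathcal V$ |
| $\mathcal N^\sharp$ | $t^{-1+7\ell}\mathcal Q_0$ |
| $\mathcal N^\flat$ | $\mathcal Q_2+t^{-1+3\ell}\mathcal A$ |

With (6.6), this gives $\mathcal Q_1\preceq\mathcal Z+\mathcal Q_2$.

*Step 3.* Let $f=\Delta_0^{-1}m'w_X$. An integration by parts gives
$$-\operatorname{Re}\langle Y^2\Delta_0f-2f,f\rangle=\|Y\nabla f\|^2+\|f\|^2 .$$
So $Y^2\Delta_0f-2f=h_0+\operatorname{div}(Yh_1)$ implies $\|f\|\lesssim\|h_0\|+\|h_1\|$.

Apply $m'$ to (6.5). By Lemma 6.1, replacing $e^{z_2}m'(q\psi_X)$ by $2f$ costs $o(1)\|f\|$, and $\|m'\psi_X\|\lesssim\|f\|$. The commutator $[m',Y^2]w_X$ is $O(\mathcal Q_1)$. The viscous term is $O(\nu^{1/2}L\mathcal V)$.

The term $t^{-1}Y\partial_Yw$ has the form $h_0+\operatorname{div}(Yh_1)$. So does the $g$-term in (6.3), because $\hat r\le|Y|+t^{-1/2}$. Finally, $\|m\psi_X\|\lesssim\|m'\psi_X\|+L^{-2}\mathcal B$. Altogether,
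$$t^\ell\mathcal Q_2\preceq t^{-1}\mathcal B+t^{-1+3\ell}\mathcal Q_0+t^{-0.505+\ell}\mathcal V+\mathcal Q_1+\mathcal Q_2 .$$
Insert Steps 1 and 2, and absorb $\mathcal Q_2$ using $\theta\ll\ell$. ∎

### 6.3. Proof of Proposition 6.1

Let $\mathcal D^2$ be $E$ with the extra weight $1+n$ in each sum. The decrease of the weights of $|\cdot|_H$ contributes at most $-\delta t^{-1}(\mathcal D^2-E)$ to $dE/dt$. The other time-dependent weights contribute at most $CE/t$.

The operator $\mathsf N$ has a good sign, if $c_0$ and $\delta_0$ are small. By Lemmas 3.1 and 6.1, viscosity contributes at most $-c\mathcal V^2+CE/t$, where $\mathcal V$ is computed with $\varpi=\vartheta$.

From now on $\mathcal Z$ is computed with $\varpi=\vartheta\langle n\rangle^{-1/2}$, and the other factor in each pairing is bounded by $\mathcal D$. For $n\le t^8$ we have $n^{\sigma-1}\le t^\delta$. For $n\ge t^8$ we have $\vartheta n^{\sigma-1}m\le1$. Hence $\mathcal B\lesssim t^{3\delta}\mathcal D$, and
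$$\mathcal Z\lesssim t^{-1+9\ell}E^{1/2}+t^{-1-\ell/2}\mathcal D+t^{-1/2-c}\mathcal V+\varepsilon t^C. \tag{6.7}$$

*The term $\|\mathsf gw\|^2$: transport.* Write the transport terms, including $a_1\partial_X$ and $\Phi_t\partial$, as $a^\circ\partial_X+b^\circ\Gamma$. For the constant terms of these series, integrate by parts and use (4.8). For the rest, use (3.1) and (3.4).

We have $|a^\circ|\lesssim t^{-1-c}$. The nonconstant part of $b^\circ$ is $\preceq t^{-2-2\delta}$. Indeed, its $z_3$-coefficient gains $t^{-c}$ by (4.8), and each other coefficient carries a weight $\preceq t^{-2\delta}$. So the transport terms contribute
$$\preceq\big(t^{-1-c+2\delta}+t\cdot t^{-2-2\delta}t^\delta\big)\mathcal D^2+E/t\lesssim t^{-1-\delta/2}\mathcal D^2+E/t .$$

*The term $\|\mathsf gw\|^2$: the remaining part.* By (6.1),
$$\|\mathsf g(|q\psi_X|+|v\cdot\nabla w^\circ|)\|\preceq\|\mathsf g\psi_X\|+t\|\mathsf g(\hat r+t^{-c})\psi_X\|+\|v\| .$$
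Since $\|Y\psi_X\|\lesssim\mathcal B$, Lemma 6.2 bounds the right side by $t^{C\theta}\mathcal Z$. We use this for the coefficients with $n\le t^4$.

For $n\ge t^4$ we bound the right side by $t^2(\|\mathsf gw\|+\|U\|)$. These coefficients contribute $\lesssim t^{-2}\mathcal D^2$.

*The term $t^2\|U\|^2$.* Up to a remainder treated like $\mathcal R$,
$$\overline{\psi_Xw}=\overline{\psi_X^\circ w}-\overline{\psi\,w_X^\circ}.$$
Thus $t\|G\|\preceq t^{-1}\mathcal A+\mathcal Q_2+\varepsilon t^C$. For $n\ge t^4$ we again use the crude bound $t\|G\|\preceq t\|w\|+\varepsilon t^C$. The given sources are $O(\varepsilon t^C)$.

*The terms with $m$ and $m'$: linear part.* The commutators with $Y^2\partial_X$ contribute $\lesssim\mathcal Q_1\mathcal D$.

The operator $ikH_k$ is skew-adjoint. By Lemma 3.1, it contributes at most
$$-c\delta_0\big\||k|^{1/2}\vartheta m'w\big\|_{H^{-1}}^2 .$$
By Lemma 6.1, the difference $e^{z_2}q\psi_X-2\Delta_0^{-1}w_X$ contributes at most $o(1)\||k|^{1/2}\vartheta mw\|_{H^{-1}}^2$. At frequencies $\le L$ this is absorbed by the previous term. At higher frequencies it is $\lesssim L^{-2}\mathcal B\mathcal D$.

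*The terms with $m$ and $m'$: nonlinear part.* The terms $\mathcal N^\flat$, $\nabla^2F_2$, $a_1w_X$ and $\Phi_t\partial w$ contribute $\preceq\mathcal Z\mathcal D$, by (6.2)–(6.4) and Lemma 6.2.

In the last term of (6.3), move $\partial\partial_X$ to the other factor and use $|g|\preceq t^{-6\ell}\mathsf h$. This gives
$$\preceq\|\Psi\|\;t^{-6\ell}\,\|\mathsf h\,\Xi m^2w_X\|\lesssim t^{-2}\mathcal D\cdot t^{-6\ell}\cdot t^{2+3\ell}\mathcal Q_1 .$$
In the term containing $M$ we use $\Xi m'\le Lt^{1+\ell}$ and the boundedness of $M$ in the norm $\|\mathsf h\,\cdot\|$. The result is the same.

*Conclusion.* Collecting these estimates,
$$\frac{dE}{dt}+\frac\delta t\mathcal D^2+c\mathcal V^2\le Ct^{C\theta}\mathcal Z\mathcal D+\frac CtE+Ct^{-1-\delta/2}\mathcal D^2 .$$
By (6.7) and Young's inequality, $dE/dt\le t^{-1+19\ell}E+\varepsilon^2t^C$. Gronwall's lemma proves the proposition for large $t_0$. ∎

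**Lemma 6.3.** *If $K$ is large, then on $[0,t_0]$ the derivatives $Z^\alpha$ of $w,\psi,U,U^e,U^\nu/\nu$ are $O(\varepsilon t_0^{-100})$ in all the norms used above. Here the weights are frozen at $t_0$. This holds for every $\nu\le1$.*

*Proof.* On this interval $\Phi=Y$. Replace $t$ by $t_0$ in $\lambda$, in $\Gamma/t$ and in the weights of $|\cdot|_H$. Multiply these weights by $(2-t/t_0)^n$, and let $E_0=\|\langle Y\rangle w\|^2+\|U\|^2$. Let $\mathcal D_0^2$ carry the extra weight $1+n$.

At $t=0$ we have $S=-\frac12y\partial_y$ and $\Gamma=\partial_y$. So (1.2) gives $E_0(0)\lesssim\varepsilon_*^2$ for large $t_0$.

Split the series at a fixed large $N_1$, and bound the low factors by Sobolev embedding. Use (3.4) for the transport and (3.5) for the remainder. The term $a_1\partial_X$ costs $t_0^{-1-c}\mathcal D_0^2$. The other terms are bounded without loss of derivatives. Hence
$$\frac{dE_0}{dt}+\frac{\mathcal D_0^2}{4t_0}\le C(t_0)\big(E_0+E_0^{1/2}\mathcal D_0^2\big),$$
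and $E_0\le C(t_0)\varepsilon_*^2$.

Sobolev embedding and $\sigma'>\sigma$ give the pointwise bounds. For $U^e$ and $U^\nu=\nu\int_0^t\bar u_{yy}$, use $S\int_0^th=\int_0^t(S+1)h$. ∎

## 7. Nonlinear stability

### 7.1. Closing the bootstrap

Suppose that $T_*>t_0$, and assume (B1)–(B3). For $n\ge t^{240\ell}$, the weight of $|\cdot|_0$ is at most $3^{-n}$ times that of $|\cdot|_H$. By (B3) and Sobolev embedding, these coefficients contribute $O(\varepsilon t^{-100})$ to every quantity in $\mathbf P$.

For smaller $n$, raising $\mu$ by $\mu_0$ costs $t^{C\ell}$. So $\mathbf P(\mu_1+\mu_0,\tau_0+C\ell)$ holds. Since $\ell\ll\tau_0$, Proposition 4.1 improves (B2) for large $t_0$. Proposition 5.1 improves (B1).

Apply Proposition 4.1 a finite number of further times. If $\mu_1$ is large, this gives $\mathbf P(\mu_0+10,C_0\theta)$. Proposition 6.1 then improves (B3).

By continuity, all these estimates hold up to $T_*$, with $B\preceq\varepsilon$. Put $y_c=\Phi(T_*,0)$. Lemma 3.2 gives $|\Phi(t,0)-y_c|\lesssim t^{-1}$. So (4.1) yields (1.4), and the velocity bound in (1.3) for $t\le T_*$.

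### 7.2. Enhanced dissipation up to $T_*$

We return to the variables $(x,y)$ and to scalar functions. Fix $t\in[t_0,T_*]$, and put $Q_0=\overline{\psi_x\psi_y}$. Let $\chi_1$ be smooth, equal to $1$ on $[0,\frac18]$ and to $0$ beyond $\frac14$. Define $h$ and $e$ by
$$(\partial_s-\nu\partial_y^2)h=\chi_1(s/t)\,\partial_yQ_0,\qquad h(0)=\bar u_{\rm in},\qquad e=\bar u-h .$$

**Lemma 7.1.** *We have $\|h(s)\|_{W^{3,\infty}}\lesssim\varepsilon$ for $s\ge t/2$. Moreover,*
$$\|\omega_{\ne}(t)\|+\|e_y(t)\|\preceq\varepsilon(\nu t^3)^{-5/4}\qquad\text{if }\nu t^3\ge t^{2\theta}.$$

*Proof.* It suffices to bound $h$ at time $t/2$. Cut the Duhamel integral into smooth dyadic pieces with $s\approx T$. The contribution of such a piece to $\partial_y^jh$, for $j\le3$, is the average over a standard Gaussian $\mathsf z$ of
$$\int\varphi(s/T)\,(\partial_y^{j+1}Q_0)\big(s,\,y+\mathsf z\sqrt{\nu(t-2s)}\big)\,ds .$$
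In the coordinate $Y$, the curve of integration satisfies $|(s\partial_s)^iY(s)|\lesssim\langle\mathsf z\rangle^iT^{-1/2}$ for $i\ge1$.

If $|Y(T)|\lesssim\langle\mathsf z\rangle T^{-1/2}$, use $|\partial_Y^jQ_0|\preceq\varepsilon s^{-3}\hat r(sr)^j$. Otherwise substitute
$$\partial_Y=\big(\tfrac12Y+sY'\big)^{-1}\Big(s\frac d{ds}-S\Big)$$
and integrate by parts. Each derivative then costs $\hat r^{-1}$. In both cases the piece is $\lesssim\varepsilon\langle\mathsf z\rangle^CT^{-1/2+C\theta}$, which is summable.

Now let $\omega'=\omega_{\ne}-e_y$. For $s\ge t/2$,
$$\frac12\frac d{ds}\|\omega'\|^2+\nu\|\nabla\omega'\|^2=-\int h_{yyy}\psi_x\psi_y .$$
Put $\mathfrak a=\varepsilon^{-1}\sup_{[t/8,t]}\|\omega_{\ne}\|$. Since $\|\omega\|$ is nonincreasing, $\mathfrak a\lesssim1$. By (4.1) and $\|\psi_y\|^2\le\|\psi\|\|\omega_{\ne}\|$,
$$\|\psi_x\|\|\psi_y\|+\|Q_0\|\preceq\varepsilon^2t^{-3}\mathfrak a^{1/2}.$$
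Take $R=t^\theta(\nu t)^{-1/2}\in[t^{1/2},t]$, and let $P_R$ now act in $y$. Estimate (4.5) and the equation for $e$ give
$$\|P_R\omega_{\ne}\|\preceq\varepsilon(R/t)^{5/2},\qquad\|P_Re_y\|\preceq\varepsilon(R/t)^2\mathfrak a^{1/2}.$$
Use $\|\nabla\omega'\|^2\ge cR^2\|\omega'\|^2-CR^2\|P_R\omega'\|^2$ and $\nu R^2=t^{2\theta-1}$. Gronwall's lemma on $[t/2,t]$ gives
$$\|\omega'(t)\|\preceq\varepsilon\big[(R/t)^{5/2}+(R/t)^2\mathfrak a^{1/2}+t^{-1}\mathfrak a^{1/4}\big].$$
Since $t^{-1}\le(R/t)^2$, a first application, at the times in $[t/8,t]$, yields $\mathfrak a\preceq(R/t)^2$. A second application yields $\|\omega'(t)\|\preceq\varepsilon(R/t)^{5/2}$. ∎

This proves (1.3) for $t\le T_*$. At $t=T_*$ we have $(\nu t^3)^{-5/4}=t^{-1.2375}$ and $\nu^{3/5}=t^{-1.206}$. Interpolation with $\|\partial_x^{n_*}\omega\|\preceq\varepsilon t^{\theta n_*}$ controls the sum over $k$, with a loss $t^{C\theta}$. Also,
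$$\|e\|_{L^\infty}\lesssim tR\sup\|Q_0\|_{L^\infty}+R^{-1/2}\|e_y\|\lesssim\varepsilon t^{-1.47}.$$
Thus, at time $T_*$,
$$\sum_{k\ne0}\|\omega_k\|+\|e_y\|\lesssim\varepsilon\nu^{3/5},\qquad\|e\|_{L^\infty}\lesssim\varepsilon\nu^{7/10},\qquad\|h\|_{W^{3,\infty}}\lesssim\varepsilon. \tag{7.1}$$

### 7.3. Late times

**Proposition 7.1.** *Suppose that (7.1) holds at a time $T$, where $e=\bar u-h$ and $h$ solves the heat equation for $t\ge T$. Then*
$$\|\omega_{\ne}(t)\|\lesssim\varepsilon\nu^{3/5}e^{-c\nu^{1/2}(t-T)}\qquad(t\ge T).$$

*Proof.* We follow [11, Sections 4 and 5], with the sharper forcing bound used in [12, 13].

Let $V=y^2+h$, with minimum at $y_0(t)$. Put $Y=\operatorname{sgn}(y-y_0)\sqrt{V-\min V}$. Taylor's formula shows that $\rho-1$ and $q-2$ are $O(\varepsilon)$ in $W^{1,\infty}$, and that $|Y_t|\lesssim\varepsilon\nu$. Hence $q\Delta^{-1}-2\Delta_0^{-1}:H^{-1}\to H^1$ and $\Delta-\Delta_0:H^1\to H^{-1}$ have norm $O(\varepsilon)$.

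Let the time norms carry the weight $e^{c\nu^{1/2}(t-T)}$, and put
$$E_k=\|\omega_k\|_{L^\infty L^2}+\nu^{1/2}\|(k,\partial_y)\omega_k\|_{L^2L^2}+(\nu|k|)^{1/4}\|\omega_k\|_{L^2L^2}+|k|^{1/2}\|u_k\|_{L^2L^2}.$$
The forcing is $-\operatorname{div}f$, where $f=(u_{\ne}+(e,0))(\omega_{\ne}-e_y)$.

Use the energy $\langle(1-\delta_0\operatorname{sgn}(k)M)\omega_k,\omega_k\rangle$. By Lemma 3.1 it dissipates the second and fourth terms of $E_k$, which absorb the $O(\varepsilon)$ errors. The third term follows by interpolation. We obtain
$$E_k\lesssim\|\omega_k(T)\|+\nu^{-1/2}\|f_{2,k}\|_{L^2L^2}+\nu^{-1/2}\min\{1,\nu^{1/3}|k|\}^{3/4}\|f_{1,k}\|_{L^2L^2}.$$
Gagliardo–Nirenberg gives
$$\|u_{2,k}\|_{L^2L^\infty}\lesssim E_k,\qquad\|u_{1,k}\|_{L^4L^\infty}\lesssim|k|^{-1/4}E_k,$$
$$\|\omega_k\|_{L^4L^2}+|k|^{1/4}\|u_{1,k}\|_{L^2L^\infty}\lesssim(\nu|k|)^{-1/8}E_k .$$
Bound the last factor in the estimate of $E_k$ by $(\nu^{1/3}|k|)^a$. Take $a=\frac18$ for $u_1\omega_{\ne}$, $a=\frac14$ for $e\,\omega_{\ne}$, and $a=\frac38$ for $u_1e_y$. Then $\mathcal E=\sum_{k\ne0}E_k$ satisfies
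$$\mathcal E\lesssim\varepsilon\nu^{3/5}+\mathcal E\big(\nu^{-7/12}\mathcal E+\nu^{-1/2}\sup_t\|e_y\|+\nu^{-2/3}\sup_t\|e\|_{L^\infty}\big).$$
The function $e$ solves the heat equation with source $\overline{u_2\omega}$, whose weighted $L^2L^2$ norm is $\lesssim\mathcal E^2$. The energy estimate and the $L^2\to L^\infty$ bound for the heat kernel give
$$\|e_y\|\lesssim\varepsilon\nu^{3/5}+\nu^{-1/2}\mathcal E^2,\qquad\|e\|_{L^\infty}\lesssim\varepsilon\nu^{7/10}+\nu^{-3/8}\mathcal E^2 .$$
Since $\frac35>\frac7{12}$ and $\frac7{10}>\frac23$, a continuity argument yields $\mathcal E\lesssim\varepsilon\nu^{3/5}$. ∎

**Proof of Theorem 1.1.** If $T_*>t_0$, the estimates for $t\le T_*$ were proved in Sections 7.1 and 7.2 and in Lemma 6.3. For $t\ge T_*$, apply Proposition 7.1 with $T=T_*$. Since $\nu^{1/2}T_*\le1$ and $\|u_{\ne}\|\le\|\omega_{\ne}\|$, it implies (1.3) after decreasing $c$.

If $T_*\le t_0$, then $\nu\ge t_0^{-2.01}$. For large $K$, (7.1) holds at time $0$ with $h=e^{\nu t\partial_y^2}\bar u_{\rm in}$. Proposition 7.1 gives (1.3), and Lemma 6.3 gives (1.4) with $y_c=0$. ∎
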